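\documentclass[aps,amssymb,showkeys]{revtex4}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\mathbb{S}}
\newcommand{\Z}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{An ADE classification of conformally invariant Markov colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The null-state equations of multiple Schramm-L\"owner evolution (SLE$_\kappa$) have a solution space of the same dimension at every speed $\kappa\in(0,8)$, and the conformal loop ensembles (CLE$_\kappa$) exist for a continuum of speeds. The unitary minimal models of conformal field theory (CFT), in contrast, occur at a discrete set of speeds and are labeled by Dynkin diagrams. In this article, we derive these speeds and diagrams from probabilistic axioms alone.

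We consider random colorings of simply connected domains by the vertices of a connected graph $G$, with disjoint simple domain walls that separate adjacent colors. We assume conformal invariance and the domain Markov property. We prove that such a coloring exists if and only if $G$ is a Dynkin diagram of type A, D, or E, an extended Dynkin diagram, or one of the three infinite diagrams, and that it is then unique. Its walls form a nested CLE$_\kappa$ with $\kappa=4h/(h+1)$, where $h$ is the Coxeter number of $G$, and with $\kappa=4$ in the extended and infinite cases. Its crossing probabilities in every polygon are explicit. In particular, the only such coloring with two colors is that of the critical Ising model. We do not assume unitarity, modular invariance, or any symmetry among the colors. The proof computes in two ways, with and without the colors, the probability that a loop merges with a chord.
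\end{abstract}

\keywords{conformal field theory, Schramm-L\"owner evolution, conformal loop ensembles, ADE classification}
\maketitle

\section{Introduction}\label{intro}

This article concerns a question raised by the work of S.\ M.\ Flores and P.\ Kleban: why should certain SLE$_\kappa$ speeds be special? In \cite{fk3}, they study the space $\mathcal{S}_N$ of M\"obius covariant solutions, with at most power-law growth, of the null-state equations
\be\label{nullstate}
\Bigg[\frac{\kappa}{4}\partial_j^2+\sum_{k\neq j}\left(\frac{\partial_k}{x_k-x_j}-\frac{(6-\kappa)/2\kappa}{(x_k-x_j)^2}\right)\Bigg]F=0,\qquad j\in\{1,2,\ldots,2N\}.
\ee
They prove that its dimension is the Catalan number $C_N$ for all $\kappa\in(0,8)$. (The growth condition was recently removed in \cite{chw}.) Their proof evaluates a set $\mathcal{B}_N$ of Coulomb gas solutions against $C_N$ boundary limits and arrives at the \emph{meander matrix}
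\be\label{meander}
M_N(\alpha,\beta)=n^{\ell(\alpha,\beta)},\qquad n=n(\kappa):=-2\cos(4\pi/\kappa).
\ee
Here $\alpha$ and $\beta$ are \emph{link patterns}, or noncrossing pairings of $2N$ points on a circle, and $\ell(\alpha,\beta)$ counts the loops formed by drawing $\alpha$ inside the circle and $\beta$ outside. This matrix degenerates at certain rational speeds, which they associate with the CFT minimal models \cite{fk3,fk4}.

The dimension of $\mathcal{S}_N$ does not detect these speeds, and neither do the standard axioms for critical interfaces. Schramm's characterization of SLE$_\kappa$ \cite{schramm} and the Sheffield-Werner characterization of CLE$_\kappa$ \cite{sw} both leave $\kappa$ free. CFT predicts something far more rigid. Unitarity restricts a central charge in $(0,1)$ to the values $1-6/h(h+1)$ with integer $h\geq3$ \cite{fqs}, and modular invariance then labels the theories by simply laced Dynkin diagrams \cite{ciz}. We show that the Markov property produces the same rigidity, once we impose it on the colors that the interfaces separate.

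To state the problem, we fix a connected simple graph $G$ with at least one edge. Its vertices, finite or countable in number, are the \emph{colors}, and $a\sim b$ means that $a$ and $b$ are adjacent. A \emph{colored polygon}
\be
Q=(\Omega;x_1,x_2,\ldots,x_{2N};\xi)
\ee
is a simply connected domain $\Omega\subsetneq\mathbb{C}$ with $2N\geq0$ marked prime ends and a color on each boundary arc between them, such that consecutive arcs have adjacent colors. A link pattern cuts $\Omega$ into $N+1$ \emph{faces}. It is \emph{compatible} with the boundary coloring $\xi$ if the arcs on any one face all have the same color. We consider only polygons with at least one compatible link pattern.

A \emph{configuration} in $Q$ consists of pairwise disjoint simple curves in $\Omega$, called \emph{walls}, together with their colors. The walls are $N$ \emph{chords} that join the marked points in a compatible link pattern, and countably many \emph{loops}. After we map $\Omega$ onto the unit disk, only finitely many loops may have diameter above any given positive number. Each face of the chords has the color of its boundary arcs. Each loop has an \emph{inner color}, adjacent to its \emph{outer color}. The latter is the inner color of the smallest loop that surrounds it, or the color of its face if the loop is \emph{outermost}. Thus, every wall has a color on either side. To \emph{reveal} a piece of a wall is to observe that piece and these two colors.

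\begin{defn}\label{markovdefn}
A \emph{Markov $G$-coloring} is a measurable family of probability measures $\PP_Q$ on configurations, one for each colored polygon $Q$, that is conformally invariant and obeys the following axioms.
\begin{enumerate}
\item\label{axloop}\textbf{Loops:} Suppose that $N=0$, and let $V\subset\Omega$ be simply connected or empty. Reveal the outermost loops that are not contained in $V$. Their interiors, and the components of what remains of $V$ after we delete these loops and interiors, are polygons $Q'$ of one color. Given what we revealed, the configurations in them are independent, with laws $\PP_{Q'}$.
\item\label{axchord}\textbf{Chords:} Reveal the chord from one marked point, either up to a stopping time or completely. This leaves one slit polygon or two polygons $Q'$. Given what we revealed, the configurations in them are independent, with laws $\PP_{Q'}$.
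\item\label{axstrand}\textbf{Strands:} Let $U$ and $V$ be Jordan domains with $\overline{U}\subset V$ and $\overline{V}\subset\Omega$. Reveal each wall that meets $\Omega\setminus V$ and avoids $U$. From each of the finitely many walls that meet both sets, reveal the maximal subarcs, or \emph{strands}, that meet $\Omega\setminus V$ and avoid $U$. Let $V^*$ be the component containing $U$ of what remains of $V$. The ends of the strands on $\partial U$ make $V^*$ a colored polygon $Q^*$, whose chords are the missing parts of the cut walls. Given everything outside $V^*$, the configuration in $V^*$ has law $\PP_{Q^*}$.
\end{enumerate}
\end{defn}

All three axioms say that the law in an unexplored domain depends only on that domain and its boundary colors. For example, consider a model that colors the faces of the hexagonal lattice, assigns a weight to the three colors around each vertex, and allows at most two colors, adjacent in $G$, to meet there. Such a model obeys the discrete forms of these axioms whatever its weights. Axiom \ref{axloop} is the restriction axiom of \cite{sw}, and axiom \ref{axchord} is that of \cite{schramm}. Axiom \ref{axstrand} adds that the law does not remember how the strands are connected outside $V^*$. Our goals are as follows:
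\begin{enumerate}
\item[(I)] Determine the graphs $G$ for which a Markov $G$-coloring exists.
\item[(II)] Determine all Markov $G$-colorings for each such graph.
\item[(III)] Find their crossing probabilities, and relate these to the meander matrix (\ref{meander}).
\end{enumerate}

We use the following known results, and we refer to them as facts (a), (b), and (c).
\begin{enumerate}
\item[(a)]\textbf{Multiple SLE.} Let $\kappa\in(0,4]$. For each link pattern $\alpha$, there is exactly one law $\SL_\alpha$ on disjoint chords with that pattern such that each chord, given the others, is an SLE$_\kappa$ in the component that they leave for it \cite{bpw}. Let $\Z_\alpha\in\mathcal{S}_N$ be the pure partition functions. They are positive and dual to the boundary limits of \cite{fk3}, and their ratios are conformally invariant \cite{pw}. For weights $y(\alpha)\geq0$, not all zero, we define
\be\label{mixture}
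\mu_y:=\frac{\sum_\alpha y(\alpha)\Z_\alpha\SL_\alpha}{\sum_\alpha y(\alpha)\Z_\alpha}.
\ee
If we reveal one chord up to a stopping time, or some chords completely, then the conditional law of the rest again has the form (\ref{mixture}). Each link pattern that remains possible keeps its weight, and $\Z_\alpha\SL_\alpha$ is replaced by its counterpart in the slit domain, or by the product of its counterparts in the remaining components. Before it returns to the boundary, a chord is locally equivalent in law to chordal SLE$_\kappa$. (See section 3 and lemma 4.8 of \cite{pw}.)

\item[(b)]\textbf{CLE.} Consider a conformally invariant random family of disjoint, non-nested simple loops that is locally finite in the above sense and obeys the uncolored form of axiom \ref{axloop} outside its loops. It is either almost surely empty or a CLE$_\kappa$ for some $\kappa\in(8/3,4]$. Conversely, CLE$_\kappa$ has these properties \cite{sw}. Iterating inside each loop gives the \emph{nested} CLE$_\kappa$. Almost surely, every nondegenerate subarc of an SLE$_\kappa$ or of a CLE$_\kappa$ loop has Hausdorff dimension $1+\kappa/8$ \cite{beffara,sw}.

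\item[(c)]\textbf{Multichordal CLE.} Let $\kappa\in(8/3,4]$, and let $\beta$ be a link pattern drawn outside $\Omega$. We let $\nu_\beta$ be the law of uncolored chords sampled from $\mu_y$ with $y(\alpha)=n^{\ell(\alpha,\beta)}$, together with independent nested CLE$_\kappa$'s in their faces. If we explore a sample of $\nu_\beta$ as in axiom \ref{axstrand}, then given everything outside $V^*$, the walls in $V^*$ have law $\nu_{\beta^*}$. Here $\beta^*$ is the exterior link pattern formed by the strands and $\beta$.
\end{enumerate}

Fact (c) is theorem 1.12 of V.\ Ambrosio, J.\ Miller, and Y.\ Yuan \cite{amy}, with two adjustments. First, they define $\nu_\beta$ as the unique law invariant under resampling pairs of chords with the connection probabilities of J.\ Miller and W.\ Werner \cite{mw}. (Uniqueness is their theorem 1.6.) These probabilities are the case $N=2$ of our formula, so fact (a) shows that our $\nu_\beta$ has this invariance. The two definitions therefore agree, as \cite{boot} also observes. Second, they condition only on the revealed walls and strands. We may also condition on the unexplored components other than $V^*$. Indeed, by fact (b), these carry independent nested CLE$_\kappa$'s even after we completely reveal all walls that meet $\Omega\setminus V$.

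The colorings that we find are continuum versions of known lattice models. V.\ Pasquier \cite{pasquier} introduced height models on Dynkin diagrams, their dilute versions appear in \cite{kostov,roche,wns}, and J.\ Cardy \cite{cardy} related their walls to SLE$_\kappa$. Their loop representation was recently used to express minimal-model correlations through CLE$_\kappa$ \cite{full}. These works start from the diagram and build a model. Our main result is the converse, that no other model satisfies the axioms, and to our knowledge it is new. We borrow from \cite{mw} the idea of reading off $n$ from a connection probability. The algebraic condition (\ref{fair}) that we reach also arises in the classification of module categories over quantum $SU(2)$ \cite{eo,dy}, and its solution is the one behind the Jones index theorem \cite{ghj}.

In section \ref{construct}, we construct the ADE colorings. In section \ref{classify}, we prove that they are the only Markov colorings and complete goals (I)--(III). Our main result is theorem \ref{maintheorem}. Appendix \ref{topappendix} proves a topological lemma, and appendix \ref{existappendix} verifies axiom \ref{axstrand} for the ADE colorings.

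\section{The ADE colorings}\label{construct}

We let $A$ be the adjacency operator of $G$. The connected simple graphs with at least one edge and $\|A\|\leq2$ are the following \cite{ghj}, and we call them \emph{ADE graphs}.
\begin{enumerate}
\item The Dynkin diagrams $A_k$ ($k\geq2$), $D_k$ ($k\geq4$), $E_6$, $E_7$, and $E_8$. Here $\|A\|=2\cos(\pi/h)$, with Coxeter number $h=k+1$, $2k-2$, $12$, $18$, and $30$ respectively.
\item The extended diagrams $\widetilde{A}_k$ ($k\geq2$), $\widetilde{D}_k$ ($k\geq4$), $\widetilde{E}_6$, $\widetilde{E}_7$, and $\widetilde{E}_8$, and the infinite diagrams $\mathbb{Z}$, $A_\infty$, and $D_\infty$. Here $\|A\|=2$, and we set $h=\infty$.
\end{enumerate}
All are trees except for the cycles $\widetilde{A}_k$. Each carries a positive function $\psi$ with $A\psi=\|A\|\psi$, unique up to scale. For finite $G$, this is the Perron-Frobenius theorem. For $\mathbb{Z}$, $A_\infty$, and $D_\infty$, the recursion gives $\psi\equiv1$, $\psi=(1,2,3,\ldots)$, and $\psi=(1,1,2,2,\ldots)$ respectively. We set
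\be\label{speed}
\kappa:=\frac{4h}{h+1}\in[3,4],\qquad\text{so that}\qquad n(\kappa)=2\cos(\pi/h)=\|A\|.
\ee
Then the following formula defines a Markov chain on the colors:
\be\label{chain}
p_{ab}:=\frac{\psi_b}{n\,\psi_a},\qquad a\sim b.
\ee

\begin{defn}\label{adedefn}
Let $G$ be an ADE graph and $Q$ a colored polygon. We give each link pattern $\alpha$ the weight
\be\label{weight}
w_\xi(\alpha):=\prod_{\text{faces $f$ of $\alpha$}}\psi_{\text{color of $f$}}
\ee
if it is compatible with $\xi$, and weight zero otherwise. With $\kappa$ given by (\ref{speed}), we sample the \emph{ADE coloring} of $Q$ in three steps.
\begin{enumerate}
\item Sample the chords from (\ref{mixture}) with $y=w_\xi$.
\item Sample independent nested CLE$_\kappa$'s in their faces.
\item Color the loops from the outside in. Independently for each loop, if its outer color is $a$, then give it inner color $b$ with probability $p_{ab}$.
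\end{enumerate}
\end{defn}

\begin{theorem}\label{exist}
The ADE coloring of an ADE graph $G$ is a Markov $G$-coloring.
\end{theorem}
\begin{proof}
Conformal invariance is clear, and axiom \ref{axloop} follows from fact (b). Axiom \ref{axchord} follows from fact (a). Indeed, a slit does not change the weight (\ref{weight}), and a complete chord factors it into the weights of the two sides. We verify axiom \ref{axstrand} in appendix \ref{existappendix}.
\end{proof}

The verification of axioms \ref{axloop} and \ref{axchord} works for any graph, any $\kappa\in(8/3,4]$, any positive $\psi$, and any Markov chain along the edges. Thus, those two axioms alone restrict neither the graph nor the speed within this range.

\section{The classification and the meander matrix}\label{classify}

Until the end of the proof of theorem \ref{maintheorem}, we consider an arbitrary Markov $G$-coloring. We write $\PP_a$ for its law in a polygon of the single color $a$. For $a\sim b$, we write $\PP_{ab}$ for its law in the unit disk with marked points $\pm1$ and boundary colors $a$ and $b$, and we call the chord of this configuration $\gamma$. By axiom \ref{axchord}, given $\gamma$, its two sides are independent with laws $\PP_a$ and $\PP_b$.

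We often use the following consequence of axiom \ref{axchord}. Let $I$ be a set of two or four marked points of a polygon, and reveal the chords from all other marked points, one after another. Let $E_I$ be the event that none of these chords ends in $I$ and that they leave all of $I$ on the boundary of one component $\Omega_I$. Then on $E_I$,
\be\label{reduce}
\text{given everything outside $\Omega_I$, the configuration in $\Omega_I$ has law $\PP_{Q_I}$,}
\ee
where $Q_I$ is the domain $\Omega_I$ with marked points $I$ and the boundary colors that it inherits.

\begin{lem}\label{slelem}
Under $\PP_{ab}$, the chord $\gamma$ is an SLE$_\kappa$ with speed $\kappa=\kappa_{ab}=\kappa_{ba}\in(0,4]$.
\end{lem}
\begin{proof}
By conformal invariance and axiom \ref{axchord}, Schramm's argument \cite{schramm} shows that $\gamma$ is an SLE$_\kappa$ with $\kappa\geq0$. We have $\kappa\leq4$ because $\gamma$ is simple \cite{rs}. The speed is the same from either end because it determines the dimension of $\gamma$.

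Suppose that $\kappa=0$. Then the chord of any polygon with two arcs, colored $a$ and $b$, is the hyperbolic geodesic, and in particular $\gamma=(-1,1)$. Let $r>0$ be the distance from zero to the union of $\{|z|\geq1/2\}$ and the loops above $\gamma$ that meet this set. We choose $\epsilon\in(0,1/2)$ with $\PP_{ab}(r>\epsilon)>0$ and apply axiom \ref{axstrand} with
\be
U=\{|z|<\epsilon/2\},\qquad V=\{|z|<1/2,\ \mathrm{Im}\,z>-\epsilon\}.
\ee
Next, we apply (\ref{reduce}) in $Q^*$ with $I=\{\pm\epsilon/2\}$. This shows that the real interval $(-\epsilon/2,\epsilon/2)$ is the geodesic of $\Omega_I$ between its marked points. By Schwarz reflection, $\Omega_I$ is then symmetric about the real axis. But $\Omega_I$ lies in $V$ and contains $\{|z|<r,\ \mathrm{Im}\,z>0\}$, which is impossible if $r>\epsilon$.
\end{proof}

Next, we consider a quadrilateral with boundary colors $a,b,a,b$. In one of its two link patterns, the \emph{$a$-crossing}, both arcs of color $a$ lie on the same face. The other is the \emph{$b$-crossing}. We write $\Z_a$ and $\Z_b$ for their pure partition functions at speed $\kappa_{ab}$.

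\begin{lem}\label{quadlem}
There is a constant $t_{ab}\in[0,\infty]$, with $t_{ba}=1/t_{ab}$, such that the following holds in every quadrilateral with colors $a,b,a,b$. The odds of the $a$-crossing against the $b$-crossing are
\be\label{odds}
t_{ab}\,\Z_a:\Z_b,
\ee
and given the link pattern $\alpha$, the chords have law $\SL_\alpha$.
\end{lem}
\begin{proof}
By (\ref{reduce}) and lemma \ref{slelem}, each chord is an SLE$_{\kappa_{ab}}$ given the other. Fact (a) then gives the last claim. Hence, the odds have the form (\ref{odds}), with $t_{ab}$ replaced by a function $t(\lambda)$ of the cross-ratio $\lambda\in(0,1)$.

We start at cross-ratio $\lambda$ and reveal one chord until the cross-ratio of the slit quadrilateral equals another value $\lambda'$. This occurs with positive probability before the chord ends, because under SLE$_\kappa$ with $\kappa>0$, the cross-ratio is a time-changed nondegenerate diffusion in $(0,1)$. At that time, fact (a) says that the conditional odds are (\ref{odds}) with coefficient $t(\lambda)$. Axiom \ref{axchord} says that the coefficient is $t(\lambda')$. Thus, $t$ is constant. Exchanging the names $a$ and $b$ inverts it.
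\end{proof}

The rest of the argument finds such quadrilaterals inside a sample of $\PP_{ab}$.

\begin{defn}\label{windowdefn}
A \emph{window} is a triple $(U,V,I)$. Here $U$ and $V$ are polygonal domains with rational vertices as in axiom \ref{axstrand}, and $I$ selects four marked points of $Q^*$, in some measurable enumeration. There are countably many windows.

Under $\PP_{ab}$, we call the window \emph{linked} if $E_I$ occurs and the walls outside $\Omega_I$ join two of its corners, $s_1$ and $s_2$, to the points $\pm1$. The remaining corners $s_3$ and $s_4$ are then joined to each other by an arc $S$ outside $\Omega_I$. By planarity, we may label the corners so that $s_1,s_2,s_3,s_4$ are in cyclic order. The sides $(s_2,s_3)$ and $(s_4,s_1)$ both have color $a$ or both have color $b$, and we say that the window \emph{faces} that color.
\end{defn}

The uncolored walls outside $\Omega_I$ determine whether a window is linked and which color it faces. Suppose that it faces $a$. Then the side $(s_1,s_2)$ has color $b$, and the side $(s_3,s_4)$ has some color $\sigma\sim a$, which we read from $S$. There are two cases inside $\Omega_I$.
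\begin{enumerate}
\item\textbf{Split:} The chords join $s_1$ with $s_2$ and $s_3$ with $s_4$. Then $S$ closes into a loop $L$ with inner color $\sigma$. No wall separates $L$ from $\gamma$, so $L$ is an outermost loop on the side of color $a$. If $\sigma=b$, then this is the $a$-crossing.
\item\textbf{Merged:} The chords join $s_2$ with $s_3$ and $s_4$ with $s_1$. Then $S$ is part of $\gamma$. This is possible only if $\sigma=b$, and it is the $b$-crossing.
\end{enumerate}
By axiom \ref{axstrand} and (\ref{reduce}), given everything outside $\Omega_I$, the configuration inside has law $\PP_{Q_I}$. The next lemma, proved in appendix \ref{topappendix}, supplies enough windows.

\begin{lem}\label{toplem}
Every configuration in the disk with marked points $\pm1$ and boundary colors $a$ and $b$ has the following properties.
\begin{enumerate}
\item\label{top1} Some window is linked, faces $a$, and is merged.
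\item\label{top2} For each outermost loop $L$ on the side of color $a$, some window is linked, faces $a$, and is split, with $S\subset L$.
\end{enumerate}
\end{lem}

\begin{lem}\label{kappalem}
We have $0<t_{ab}<\infty$ for all $a\sim b$. Moreover, there is one $\kappa\in(8/3,4]$ such that $\kappa_{ab}=\kappa$ for all $a\sim b$, and such that the uncolored loops under each $\PP_a$ form a nested CLE$_\kappa$.
\end{lem}
\begin{proof}
By item \ref{top1} of lemma \ref{toplem}, some fixed window is linked, faces $a$, and is merged with positive $\PP_{ab}$-probability. Thus, the $b$-crossing has positive probability in some quadrilateral, so $t_{ab}<\infty$. Exchanging $a$ and $b$ gives $t_{ab}>0$.

For the same window, we consider the event that it is linked, faces $a$, has $\sigma=b$, and has an arc $S$ of dimension $1+\kappa_{ab}/8$. This event depends only on the outside of $\Omega_I$. It has positive probability, since $S\subset\gamma$ in the merged case. Because $t_{ab}>0$, the window is split with positive conditional probability on this event. Hence, with positive probability, an outermost loop on the side of color $a$ contains an arc of dimension $1+\kappa_{ab}/8$.

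That side has law $\PP_a$. By axiom \ref{axloop} and fact (b), the outermost loops under $\PP_a$ are either absent or form a CLE$_{\kappa_a}$ with $\kappa_a\in(8/3,4]$. We have just seen that they are present and that $\kappa_a=\kappa_{ab}$. Likewise $\kappa_b=\kappa_{ab}$. Because $G$ is connected, all of these speeds are equal. Finally, axiom \ref{axloop} with $V=\emptyset$ says that given the outermost loops and their inner colors, the interiors are independent, with the laws of those colors. Induction on the depth of nesting shows that the uncolored loops form a nested CLE$_\kappa$.
\end{proof}

From here on, $n=n(\kappa)\in(0,2]$. The next lemma is the central step.

\begin{lem}\label{mainlem}
Under $\PP_a$, given the outermost loops, their inner colors are independent, and each equals $b\sim a$ with probability $t_{ab}/n$. In particular,
\be\label{fair}
t_{ab}\,t_{ba}=1\quad\text{for all $a\sim b$},\qquad\qquad\sum_{b\sim a}t_{ab}=n\quad\text{for all $a$}.
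\ee
\end{lem}
\begin{proof}
We fix $b\sim a$ and a window, and we work under $\PP_{ab}$. Let $B$ be the event that the window is linked and faces $a$. Let $\mathcal{E}$ be the $\sigma$-algebra of the colored configuration outside $\Omega_I$, and let $\mathcal{G}\subset\mathcal{E}$ be that of its uncolored walls. Then $B\in\mathcal{G}$, and the color $\sigma$ is $\mathcal{E}$-measurable. We let $\rho$ be the pure partition function of the split pattern divided by that of the merged pattern, which is $\mathcal{G}$-measurable. We let $\Lambda$ be the law in $\Omega_I$ of two chords sampled from $\SL_{\mathrm{split}}$, with independent nested CLE$_\kappa$'s in their faces.

\smallskip\noindent
\textbf{Calculation without colors:} By lemma \ref{kappalem}, the uncolored walls form a multichordal CLE$_\kappa$ with one chord. The split pattern closes one more loop than the merged pattern does. Facts (c) and (a) therefore give
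\be\label{uncolored}
\PP_{ab}(\mathrm{split}\,|\,\mathcal{G})=n\rho\;\PP_{ab}(\mathrm{merged}\,|\,\mathcal{G})\qquad\text{on $B$.}
\ee
Given $\mathcal{G}$ and the split pattern, the walls in $\Omega_I$ have law $\Lambda$.

\smallskip\noindent
\textbf{Calculation with colors:} On $B\cap\{\sigma=b\}$, the quadrilateral has colors $a,b,a,b$. Lemma \ref{quadlem} therefore gives
\be\label{colored}
\PP_{ab}(\mathrm{split}\,|\,\mathcal{E})=t_{ab}\,\rho\;\PP_{ab}(\mathrm{merged}\,|\,\mathcal{E})\qquad\text{on $B\cap\{\sigma=b\}$.}
\ee
On this event, given $\mathcal{E}$ and the split pattern, the uncolored walls in $\Omega_I$ again have law $\Lambda$, by lemmas \ref{quadlem} and \ref{kappalem} and axiom \ref{axchord}.

\smallskip\noindent
\textbf{Comparison:} Let $\Phi\geq0$ be a measurable function of all the uncolored walls. Let $\Lambda\Phi$ be the $\mathcal{G}$-measurable function that we obtain by integrating the walls in $\Omega_I$ against $\Lambda$. Then
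\be\label{compare}
\begin{aligned}
\EE_{ab}[\Phi;\,B,\ \mathrm{split},\ \sigma=b]
&=t_{ab}\,\EE_{ab}[\rho\,\Lambda\Phi;\,B,\ \mathrm{merged},\ \sigma=b]\\
&=t_{ab}\,\EE_{ab}[\rho\,\Lambda\Phi;\,B,\ \mathrm{merged}]\\
&=\frac{t_{ab}}{n}\,\EE_{ab}[\Phi;\,B,\ \mathrm{split}].
\end{aligned}
\ee
The first equality is (\ref{colored}), the second holds because merging forces $\sigma=b$, and the third is (\ref{uncolored}).

Equation (\ref{compare}) says that on the event that the window is linked, faces $a$, and is split, the loop containing $S$ has inner color $b$ with probability $t_{ab}/n$, given all the uncolored walls. By item \ref{top2} of lemma \ref{toplem}, countably many such events account for all outermost loops on the side of color $a$. That side has law $\PP_a$, and $b\sim a$ is arbitrary. We conclude that under $\PP_a$, given the uncolored loops, any one outermost loop has inner color $b$ with probability $t_{ab}/n$. Summing over $b$ gives (\ref{fair}).

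It remains to prove independence. Let $L_1,L_2,\ldots,L_k$ be the outermost loops around $k$ given points, on the event that they are distinct. Some polygonal Jordan domain $V$ with rational vertices contains $L_1$ and avoids the others. We apply axiom \ref{axloop} with this $V$. It reveals $L_2,\ldots,L_k$ with their colors, and it leaves $L_1$ as an outermost loop in a component with law $\PP_a$. By the previous paragraph, the color of $L_1$ has the stated law given all outermost loops and the colors of $L_2,\ldots,L_k$. There are countably many choices of $V$, so induction on $k$ finishes the proof.
\end{proof}

We can now prove the main result of this article.

\begin{theorem}\label{maintheorem}
Let $G$ be a connected simple graph with countably many vertices and at least one edge. Then the following are true.
\begin{enumerate}
\item\label{item1} A Markov $G$-coloring exists if and only if $G$ is an ADE graph.
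\item\label{item2} In that case, it is unique and equals the ADE coloring of definition \ref{adedefn}.
\item\label{item3} With one boundary color, its walls form a nested CLE$_\kappa$. The speed and the central charge $c=(6-\kappa)(3\kappa-8)/2\kappa$ are
\be
\kappa=\frac{4h}{h+1},\qquad c=1-\frac{6}{h(h+1)},\qquad h\in\{3,4,\ldots,\infty\}.
\ee
\item\label{item4} In any colored polygon, its chords join in the link pattern $\alpha$ with probability
\be\label{crossing}
\frac{w_\xi(\alpha)\,\Z_\alpha}{\Z_\xi},\qquad\Z_\xi:=\sum_\beta w_\xi(\beta)\,\Z_\beta.
\ee
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{exist} gives existence, and items \ref{item3} and \ref{item4} follow from item \ref{item2}. It remains to show that any Markov $G$-coloring is an ADE coloring.

First, we determine the graph. Because $t_{ab}t_{ba}=1$, every finitely supported real function $f$ on the colors satisfies
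\be\label{amgm}
|\langle f,Af\rangle|\leq\sum_{\text{edges }\{a,b\}}2|f_af_b|\leq\sum_{\text{edges }\{a,b\}}\left(t_{ab}f_a^2+t_{ba}f_b^2\right)=n\|f\|^2,
\ee
where the last equality is (\ref{fair}). Hence $\|A\|\leq n\leq2$, and $G$ is an ADE graph.

Next, we determine $t$ and $\kappa$. If $G$ is a tree, then $t_{ab}=\psi_b/\psi_a$ for some positive function $\psi$. If $G$ is a cycle, then $f\equiv1$ forces equality in (\ref{amgm}), so $t\equiv1$ and we take $\psi\equiv1$. In either case, (\ref{fair}) becomes $A\psi=n\psi$. For finite $G$, the Perron-Frobenius theorem gives $n=\|A\|$. For infinite $G$, we have $2=\|A\|\leq n\leq2$. Thus, $\psi$ is the function of section \ref{construct}. Because $n(\kappa)$ is injective on $(8/3,4]$, the speed is (\ref{speed}). Lemmas \ref{kappalem} and \ref{mainlem} and axiom \ref{axloop} now show that each $\PP_a$ is the ADE coloring.

Finally, we consider a general polygon. By axiom \ref{axchord}, its faces carry independent ADE colorings given the chords. By (\ref{reduce}) and fact (a), the chords have law $\mu_y$ for some weights $y$ supported on the compatible link patterns. We must show that $y/w_\xi$ is constant on these patterns.

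Suppose that two links of a compatible pattern $\alpha$ border a common face of color $a$, and that the faces across them both have color $b$. Reconnecting the two links gives a compatible pattern $\alpha'$, which we call a \emph{flip} of $\alpha$. It has one more face of color $a$ and one fewer of color $b$, so $w_\xi(\alpha)=t_{ab}\,w_\xi(\alpha')$. If $y(\alpha)+y(\alpha')>0$, then with positive probability the other chords realize the links common to $\alpha$ and $\alpha'$. Given those chords, fact (a) shows that the odds of $\alpha$ against $\alpha'$ are $y(\alpha)\Z_a:y(\alpha')\Z_b$. By (\ref{reduce}), they also equal (\ref{odds}). Thus $y(\alpha)=t_{ab}\,y(\alpha')$, and flips preserve $y/w_\xi$.

Any two compatible patterns $\alpha$ and $\beta$ are connected by flips. Indeed, for $N\geq2$, the pattern $\alpha$ links two neighboring points $x_i$ and $x_{i+1}$. The arcs just before $x_i$ and just after $x_{i+1}$ therefore have the same color. If $\beta$ does not link these points, then its links at $x_i$ and $x_{i+1}$ border a common face, and the faces across them have that same color. One flip of $\beta$ thus creates the link. We delete this common link and use induction on $N$. Hence, $y$ is proportional to $w_\xi$.
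\end{proof}

Two special cases give axiomatic characterizations of familiar models.

\begin{cor}\label{isingcor}
The only Markov coloring with two colors is the nested CLE$_3$ with alternating colors, which is the scaling limit of the critical Ising model \cite{bh}. The only Markov coloring by the integers, with steps $\pm1$ across its walls, is the nested CLE$_4$ with independent fair steps, which gives the heights of the Gaussian free field on its level loops \cite{asw}.
\end{cor}
\begin{proof}
Apply theorem \ref{maintheorem} to $G=A_2$, where $h=3$, and to $G=\mathbb{Z}$. In both cases, $\psi$ is constant.
\end{proof}

The speeds (\ref{speed}) with $h<\infty$ are among the exceptional speeds of \cite{fk3}. The following corollary identifies the span of the Coulomb gas set $\mathcal{B}_N$ at these speeds with the span of the partition functions of the coloring.

\begin{cor}\label{meandercor}
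Let $G$ be a finite ADE graph and $N\geq1$. Then the functions $\Z_\xi$ in (\ref{crossing}) span the same subspace of $\mathcal{S}_N$ as $\mathcal{B}_N$ does. This subspace is proper if and only if $h\leq N+1$.
\end{cor}
\begin{proof}
We draw $\alpha$ and $\beta$ on opposite hemispheres. The boundary colorings $\xi=(\xi_1,\ldots,\xi_{2N})$ compatible with both are the colorings of the regions cut out by the resulting $\ell(\alpha,\beta)$ loops, with adjacent colors across each loop. The Euler characteristic $\chi(R)$ of a region $R$ is its number of faces minus its number of equatorial arcs. After we declare one region, of color $a$, to be the outside, we therefore have
\be
\frac{w_\xi(\alpha)\,w_\xi(\beta)}{\prod_i\psi_{\xi_i}}=\prod_R\psi_R^{\chi(R)}=\psi_a^2\prod_{\text{loops}}\frac{\psi_{\mathrm{inner}}}{\psi_{\mathrm{outer}}}.
\ee
Summing over the colors, innermost loops first, gives a factor of $n$ for each loop:
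\be
\sum_\xi\frac{w_\xi(\alpha)\,w_\xi(\beta)}{\prod_i\psi_{\xi_i}}=\Big(\sum_a\psi_a^2\Big)M_N(\alpha,\beta).
\ee
Hence, the range of $M_N$ is the span of the vectors $w_\xi$. By lemma 6 of \cite{fk3} and its proof, the elements of $\mathcal{B}_N$ are the functions $\sum_\alpha M_N(\alpha,\beta)\Z_\alpha$, and at the speed (\ref{speed}) they are linearly dependent if and only if $h\leq N+1$.
\end{proof}

\section{Summary}

We have classified the conformally invariant Markov colorings whose domain walls are disjoint simple curves. By theorem \ref{maintheorem}, there is exactly one for each ADE graph and none for any other graph. Their central charges are the unitary values $1-6/h(h+1)$ with $h\geq3$, together with $c=1$. The reason is that the Markov property attaches to each edge of $G$ a single constant $t_{ab}$, the coefficient in the crossing odds (\ref{odds}), while forgetting the colors must give the loop weight $n(\kappa)$. These two requirements combine into the eigenvalue equation (\ref{fair}), and $n(\kappa)\leq2$ leaves only the ADE graphs.

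The assumption on the walls is a real restriction. It excludes walls that touch, as in critical percolation, where the lattice models suggest a second series with $\kappa=4h/(h-1)$. It also excludes walls that branch, as in the three-state Potts model with all three spin values visible. We make no claim about these cases. We also do not prove that any lattice model converges, and we do not determine the operator content of the colorings.

\appendix

\section{A proof of lemma \ref{toplem}}\label{topappendix}

For item \ref{top1}, we let $F$ be the side of $\gamma$ with color $b$. For item \ref{top2}, we let $F$ be the side with color $a$. We first construct a simple arc $\zeta$ whose interior lies in $F$ and meets no wall. In item \ref{top1} it joins two distinct points $u,v\in\gamma$, and in item \ref{top2} it joins a point $u\in\gamma$ to a point $v\in L$. These points lie in the open disk.

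Consider the closed Jordan disks bounded by the outermost loops in $F$, omitting $L$ in item \ref{top2}. They are disjoint, and only finitely many have diameter above any given positive number. With the remaining points, they thus form an upper semicontinuous decomposition of the sphere into nonseparating continua. By Moore's theorem \cite{moore}, collapsing each disk to a point yields a sphere. The quotient map is injective on $\partial F$ and on $L$. So the image of $F$ in item \ref{top1} is a Jordan domain, and the image of the part of $F$ outside $L$ in item \ref{top2} is an annulus bounded by two disjoint Jordan curves.

In either case, this image contains uncountably many disjoint crosscuts with endpoints on the required curves. One of them avoids the countably many collapsed points. The quotient map is a continuous bijection from the compact preimage of this crosscut onto the crosscut. That preimage is therefore a simple arc, and we take it as $\zeta$.

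Next, we choose a point $z\notin\zeta$. In item \ref{top1} it lies on $\gamma$ between $u$ and $v$, and in item \ref{top2} it lies on $L$. A simple arc has arbitrarily thin neighborhoods that are Jordan domains. Hence, there are polygonal Jordan domains with rational vertices such that
\be
\zeta\subset U,\qquad\overline{U}\subset V,\qquad\overline{V}\subset\{|w|<1\},\qquad z\notin V.
\ee
We explore as in axiom \ref{axstrand}. The points $u$ and $v$ lie in $U$, on walls that leave $V$, so each lies on a chord of $Q^*$. These two chords are different. In item \ref{top1}, this is because the point $z$ between them is revealed, and in item \ref{top2}, they belong to different walls. We let $I$ be their four ends. The arc $\zeta\subset V^*$ joins the two chords and meets no other, so $E_I$ occurs and the face between them in $\Omega_I$ lies in $F$.

In item \ref{top1}, both chords belong to $\gamma$. The window is therefore linked and merged, with $S$ the part of $\gamma$ between them. The face between the chords has color $b$, so the window faces $a$. In item \ref{top2}, one chord belongs to $\gamma$ and the other to $L$. The window is therefore linked and split, with $S$ the rest of $L$. The face between the chords has color $a$, so the window again faces $a$. This proves lemma \ref{toplem}.

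\section{A proof of theorem \ref{exist}}\label{existappendix}

In this appendix, we verify axiom \ref{axstrand} for the ADE coloring. We fix $Q$, $U$, and $V$, and we choose any exterior link pattern $\beta$ for $Q$. By definition \ref{adedefn}, the law of the uncolored walls has density proportional to
\be\label{density}
w_\xi(\alpha)\,n^{-\ell(\alpha,\beta)}
\ee
with respect to $\nu_\beta$, where $\alpha$ is the link pattern of the chords of $Q$.

Let $\mathcal{A}$ be the finite family consisting of these chords and of the loops that meet $\Omega\setminus V$ and either meet or surround $U$. Any loop that surrounds a member of $\mathcal{A}$ also belongs to $\mathcal{A}$. So if $\mathcal{A}$ has $m$ loops, then by (\ref{chain}), the probability of a consistent coloring of $\mathcal{A}$, given the uncolored walls, is
\be\label{likelihood}
n^{-m}\prod_{\text{loops of }\mathcal{A}}\frac{\psi_{\mathrm{inner}}}{\psi_{\mathrm{outer}}}.
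\ee

We condition on the uncolored walls outside $V^*$ and on the colors of the pieces of $\mathcal{A}$ outside $V^*$. These determine the boundary coloring $\xi^*$ of $Q^*$. Let $\alpha^*$ be the link pattern of the chords of $Q^*$. It completes the observed colors to a consistent coloring of $\mathcal{A}$ if and only if it is compatible with $\xi^*$. Both (\ref{density}) and (\ref{likelihood}) depend on the inside of $V^*$ only through $\alpha^*$. Hence, fact (c) and Bayes' rule show that the uncolored walls in $V^*$ consist of chords with law $\mu_y$ and independent nested CLE$_\kappa$'s in their faces. Here $y$ vanishes on incompatible patterns, and otherwise
\be\label{posterior}
y(\alpha^*)=n^{\ell(\alpha^*,\beta^*)-\ell(\alpha,\beta)-m}\;w_\xi(\alpha)\prod_{\text{loops of }\mathcal{A}}\frac{\psi_{\mathrm{inner}}}{\psi_{\mathrm{outer}}}.
\ee
We show that this is proportional to $w_{\xi^*}(\alpha^*)$. There is nothing to prove if $Q^*$ has no marked points, so we assume that it has some.

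\smallskip\noindent
\textbf{The power of $n$:} Joining the chords of $Q$ through $\beta$ turns $\mathcal{A}$ into $\ell(\alpha,\beta)+m$ closed curves. Exactly $\ell(\alpha^*,\beta^*)$ of them enter $V^*$, and the others do not depend on $\alpha^*$. Thus, the power of $n$ in (\ref{posterior}) is constant.

\smallskip\noindent
\textbf{The remaining factors:} The walls of $\mathcal{A}$ cut $\Omega$ into finitely many regions $R$, each with one color. Every face of $\alpha$ has Euler characteristic one. Inserting a loop creates a disk of its inner color and lowers by one the Euler characteristic of a region of its outer color. Therefore,
\be\label{euler}
w_\xi(\alpha)\prod_{\text{loops of }\mathcal{A}}\frac{\psi_{\mathrm{inner}}}{\psi_{\mathrm{outer}}}=\prod_R\psi_R^{\chi(R)}.
\ee
We choose a closed topological disk $\Delta$ that lies in $V^*$ except for the marked points of $Q^*$, which lie on its boundary. An isotopy inside $V^*$ moves the chords of $Q^*$ into $\Delta$ and does not change (\ref{euler}). The arcs of $\partial\Delta$ between the marked points then cut the regions into the faces of $\alpha^*$ and some outer pieces. The arcs, the outer pieces, and their colors do not depend on $\alpha^*$. Moreover, $\chi(R)$ equals the number of faces in $R$, minus the number of arcs in $R$, plus the Euler characteristics of the outer pieces in $R$. Hence, (\ref{euler}) is a constant multiple of $w_{\xi^*}(\alpha^*)$.

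\smallskip
Finally, we consider the loops that do not belong to $\mathcal{A}$. Given the colors of $\mathcal{A}$, they are colored by independent copies of the chain (\ref{chain}), started from the colors of the regions. Those outside $V^*$ lie in the outer pieces, whose colors do not depend on the inside of $V^*$. Conditioning on their colors therefore does not change the law in $V^*$. Those inside $V^*$ are colored starting from the colors of the faces of $\alpha^*$. Thus, given everything outside $V^*$, the configuration in $V^*$ is the ADE coloring of $Q^*$. This completes the proof of theorem \ref{exist}.

\end{document}
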